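# Homological theorems for singular rings of mixed characteristic in low degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schoutens proved several homological conjectures for algebras defined in bounded degree over a discrete valuation ring of large residue characteristic $p$. These conjectures are now known unconditionally. We show that in Schoutens's setting their regularity hypotheses can be weakened to "log terminal" or "pseudo-rational", with a degree bound on only one of the rings involved. For the Direct Summand Theorem, $p$ must also exceed a constant multiple of the ramification index, and this condition is optimal up to the constant. The main step is a mixed characteristic analogue of the theorem of Hara and Mehta–Srinivas: in bounded degree, $+$-test modules and multiplier modules agree up to a factor $p^{O(1/p)}$.

## 1. Introduction

Throughout, $V$ is a discrete valuation ring (DVR) of mixed characteristic $(0,p)$, with uniformizer $\pi$, fraction field $K$, residue field $k$, and $pV=\pi^eV$. A local ring has **complexity at most $c$** if it has the form
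$$R=(V[T_1,\dots,T_N]/I)_{\mathfrak m},$$
where $N\le c$, the ideal $I$ is generated by polynomials of degree at most $c$, and $\mathfrak m$ is a prime containing $I$ and $\pi$. The valuations of the coefficients are not bounded.

### Previous results

Schoutens [Sch] proved five theorems when all the data have bounded complexity and $p$ is large: the Direct Summand, Monomial, Improved New Intersection and Hochster–Roberts Theorems, and the vanishing of maps of Tor. All five now hold without restriction, by André [An1, An2] and Heitmann–Ma [HM]; see also Bhatt [Bh1, Bh2]. The Monomial and Improved New Intersection Theorems hold for every Noetherian local ring, and we add nothing to them. The other three assume that a certain ring is regular.

Over a field of characteristic zero, rational singularities suffice for the Hochster–Roberts Theorem (Boutot [Bo]) and for the target ring in the vanishing of maps of Tor (Ma [Ma]). In mixed characteristic, the best results I know of are the following. Recall that a *splinter* is a ring that is a direct summand of each of its finite extensions.

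* Pure subrings of regular rings are pseudo-rational [HM]. The property of being a birational derived splinter, which does not include Cohen–Macaulayness, descends along cyclically pure maps [Ly].
* Kawamata log terminal (klt) singularities are splinters in dimension two when $p>5$ [MSTWW]. In arbitrary dimension this is known for special classes, such as deformations of strongly $F$-regular rings [MS], cones over certain smooth hypersurfaces [Yo], and certain diagonal hypersurfaces [Ya].
* Suitably perturbed $+$-test ideals agree with multiplier ideals after inverting $p$ [B+2].
* The plus-pure threshold of [CPQST] is at most the log canonical threshold. Equality is known in examples, such as $x^a+y^b$ over $\mathbb Z_p$ [Ya].

### New results

**Theorem A.** *For every $c$ there is a constant $C$ such that the following statements hold for every $V$ and every $R$ of complexity at most $c$.*

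1. **(Direct summands.)** *Suppose that $R$ is normal and flat over $V$, that $bK_R$ is Cartier, and that $p>Cbe$. If $R$ is klt, then every module-finite extension $R\subset S$ splits. The same holds if, instead, $(R,\Delta)$ is klt and $b(K_R+\Delta)$ is Cartier, where $\Delta\ge0$ is supported on the zero set of $\pi f$ and $0\neq f\in R$ is the image of a polynomial of degree at most $c$.*
2. **(Parameter ideals.)** *If $R$ is pseudo-rational and flat over $V$, and $p>Ce$, then every ideal generated by a system of parameters is contracted from every module-finite extension. If $R$ is also Gorenstein, it is a splinter.*
3. **(Hochster–Roberts.)** *If $p>C$ and $R\to S$ is cyclically pure, where $S$ is any Noetherian ring with pseudo-rational local rings, then $R$ is pseudo-rational. In particular, $R$ is Cohen–Macaulay.*
4. **(Maps of Tor.)** *Let $p>C$, and let $R$ be module-finite and torsion-free over a regular local ring $A$. For every homomorphism from $R$ to a pseudo-rational local ring $T$, every $A$-module $M$ and every $i\ge1$, the map $\operatorname{Tor}_i^A(M,R)\to\operatorname{Tor}_i^A(M,T)$ is zero.*

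No bound is imposed on $S$, $A$, $T$ or $M$. Since $\mathbb Q$-Gorenstein splinters are klt [B+1], part (1) characterizes the splinters in its range. Parts (1) and (2) fail for $c=3$, $b=1$ and $e=p$, for infinitely many $p$ (§7). They also fail over $k[[t]]$, so they cannot be obtained by transferring the corresponding equal characteristic statement as in [Sch].

To state the comparison theorem, let $(R,\mathfrak m)$ be an excellent local domain of dimension $d$ and mixed characteristic, with absolute integral closure $R^+$. Let $w\in R^+$ satisfy $w^m\in R\setminus\{0\}$ for some $m\geq1$, and put $\operatorname{div}w=\frac1m\operatorname{div}(w^m)$. Write $H^i_{\mathfrak m}(Z,-)$ for the cohomology of $R\Gamma_{\mathfrak m}R\Gamma(Z,-)$. For a normal alteration $Z\to\operatorname{Spec}R$, set
$$N_Z(w)=\ker\big(H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(Z,\mathcal O_Z(\lfloor\operatorname{div}w\rfloor))\big).$$
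Let $N_{\rm bir}(w)$ be the union of the $N_Z(w)$ over birational $Z$, and let
$$N_+(w)=\ker\big(H^d_{\mathfrak m}(R)\xrightarrow{\ w\ }H^d_{\mathfrak m}(R^+)\big).$$
Their annihilators in the Matlis dual $\widehat\omega_R$ of $H^d_{\mathfrak m}(R)$ are, respectively, the *multiplier module* $\mathcal J(\omega_R,w)$ and the *$+$-test module* $\tau_+(\omega_R,w)$. Put
$$\delta_n=\frac{(n+1)(n+2)}{2(p-1)}.$$

**Theorem B.** *For every $c$ there is $C$ with the following property. Let $p>C$, and let $R$ be a domain, flat over $V$, of complexity at most $c$ and transcendence degree $n$ over $V$. Let $0\ne f\in R$ be the image of a polynomial of degree at most $c$, let $h\in R$ divide a power of $\pi f$, and let $t\in\mathbb Q_{\ge0}$. Then*
$$\mathcal J(\omega_R,h^tp^{\delta_n})\subset\tau_+(\omega_R,h^t)\subset\mathcal J(\omega_R,h^t).$$
*If $b\geq1$ is an integer with $bt\in\mathbb Z$ and $p>Cbe$, then $\tau_+(\omega_R,h^t)=\mathcal J(\omega_R,h^t)$.*

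The right-hand inclusion is known. The left-hand inclusion and the equality are new. For regular $R$, the plus-pure and log canonical thresholds are
$$\operatorname{ppt}(f)=\sup\{t:N_+(f^t)=0\},\qquad \operatorname{lct}(f)=\sup\{t:N_{\rm bir}(f^t)=0\}.$$

**Corollary C.**

1. *Let $R=V[T_1,\dots,T_n]_{\mathfrak m}$ with $n\le c$ and $\pi\in\mathfrak m$. If $0\neq f\in\mathfrak m$ has degree at most $c$ and $p>C$, then $(1-e\delta_n)\operatorname{lct}(f)\le\operatorname{ppt}(f)\le\operatorname{lct}(f)$.*
2. *Let $0\neq f\in\mathbb Z[T_1,\dots,T_n]$ vanish at the origin. For all but finitely many $p$, the $+$-test ideal and the multiplier ideal of $f^t$ at $(p,T)\subset\mathbb Z_p[T]$ coincide for every rational $t\geq 0$. In particular, $\operatorname{ppt}(f)$ equals the complex log canonical threshold of $f$ at the origin.*

The constants $C$ are not made effective.

### Method

We first construct semistable alterations of bounded degree from universal families that are smooth over $\mathbb Z$. This is in the spirit of Denef's proof of the Ax–Kochen theorem [De]. Parts (3) and (4) of Theorem A then follow by splitting arguments like those of [Ko, Ma].

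Because these alterations come from universal families, they lift to $A_{\rm inf}/\xi^2$. The lift splits a Galois cohomology complex up to a small power of $p$, and this gives Theorem B. The splitting is an analogue of Deligne–Illusie [DI]. We construct it from the torsor of lifts of Abbes–Gros–Tsuji [AGT] and Faltings's local computation [Fa].

## 2. Preliminaries

Except in Lemma 2.2 and in $\widehat\omega_R$, a hat denotes $p$-adic completion. We use the following results.

**(F1)** (Bhatt [Bh2]; see also [B+1, §§3–4].) If $P$ is an excellent regular local ring of mixed characteristic, then $P^+/p^m$ is faithfully flat over $P/p^m$ for all $m$. If $R$ is as in §1 and $Z$ is a normal proper birational model, then $H^d_{\mathfrak m}(R^+)\cong H^d_{\mathfrak m}(Z^+,\mathcal O)$. Consequently $N_{\rm bir}(w)\subset N_+(w)$.

**(F2)** (Bhatt–Scholze [BS, Theorems 7.4 and 10.11, and 8.12–8.14].) Let $B$ be a perfectoid ring, let $g\in B$, and let $S$ be a finite, finitely presented $B$-algebra. There is a universal perfectoid $S$-algebra $S_{\rm perfd}$. Its formation commutes with completed derived base change to other perfectoid $B$-algebras. The map $B\to(B/g)_{\rm perfd}$ is surjective. If a map $S\to S'$ of such algebras becomes an isomorphism on inverting $g$, then the two maps
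$$S_{\rm perfd}\to S'_{\rm perfd},\qquad (S/g)_{\rm perfd}\to(S'/g)_{\rm perfd}$$
have the same cone.

**(F3)** (Almost purity, due to Faltings, Scholze and Kedlaya–Liu; see [DK] for the uncompleted form.) Let $S$ be a normal domain containing all roots of $p\ne0$, with $\widehat S$ perfectoid. Let $S'$ be its integral closure in a finite Galois extension such that $S'[1/p]$ is étale over $S[1/p]$. Then $S'$ is almost finite étale over $S$. In particular, for all rational $\varepsilon>0$, the element $p^\varepsilon$ lies in the image of the trace, and so kills the higher Galois cohomology of $S'$.

**(F4)** (Adiprasito–Liu–Temkin [ALT], building on Abramovich–Karu [AK].) Let $\mathcal X\to B_0$ be a surjective morphism of projective varieties over $\overline{\mathbb Q}$ with geometrically integral generic fibre, and let $\mathcal Z\subsetneq\mathcal X$ be closed. There are a projective alteration $B\to B_0$ and a projective modification $\mathcal Y$ of the main component of $\mathcal X\times_{B_0}B$ such that $\mathcal Y\to B$ is semistable, with the preimage of $\mathcal Z$ in its boundary.

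Here "semistable" means that $\mathcal Y$ and $B$ are smooth with simple normal crossings boundaries and the map is log smooth. Moreover, the boundary coordinates of $B$ locally pull back to products of disjoint sets of boundary coordinates of $\mathcal Y$.

**Lemma 2.1.** *If $Y\to\operatorname{Spec}R$ is a normal alteration of degree prime to $p$, then $N_Y(w)\subset N_{\rm bir}(w)$.*

*Proof.* By flattening, there is a normal proper birational model $Z$ whose normalization $Z'$ in the function field of $Y$ maps to $Y$. Sections of $\mathcal O(\lfloor\operatorname{div}w\rfloor)$ are the rational functions $a$ such that $aw$ is integral. So the trace divided by the degree retracts this sheaf on $Z'$ onto the corresponding sheaf on $Z$. Hence $N_Y(w)\subset N_{Z'}(w)=N_Z(w)$. ∎

A local ring $(T,\mathfrak t)$ of dimension $l$ is *pseudo-rational* if it is normal, Cohen–Macaulay and analytically unramified, and $H^l_{\mathfrak t}(T)\to H^l_{\mathfrak t}(W,\mathcal O_W)$ is injective for every normal proper birational $W$. Regular local rings are pseudo-rational [LT].

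**Lemma 2.2.** *Let $R\to T$ be a homomorphism of Noetherian rings with $T$ local and pseudo-rational. Let $Y$ be proper over $R$. Suppose that $Y\otimes_R\operatorname{Frac}T$ has a closed point whose degree $m$ is invertible in $T$. Then $R\to T$ factors through $R\to R\Gamma(Y,\mathcal O_Y)$ in the derived category $D(R)$.*

*Proof.* Let $Z\subset Y\otimes_RT$ be the closure of the point. Choose a blow-up $W$ of $\operatorname{Spec}T$ over which the strict transform $Z'$ is finite flat of degree $m$. By Rees's theorem on analytically unramified rings, we may take $W$ normal. The trace splits $R\Gamma(W,\mathcal O)\to R\Gamma(Z',\mathcal O)$. It therefore suffices to split $T\to R\Gamma(W,\mathcal O)$, and we may check this over the $\mathfrak t$-adic completion $\widehat T$.

The Grothendieck dual of this map is a map $Q\to\omega_{\widehat T}[l]$. Here $Q$ lies in degrees $\ge-l$, and $H^{-l}(Q)$ is the module of sections of the canonical sheaf of $W\otimes\widehat T$. The map $H^{-l}(Q)\to\omega_{\widehat T}$ is surjective by pseudo-rationality and local duality. It becomes an isomorphism on inverting some nonzero element of $T$, and that element is a nonzerodivisor on the canonical sheaf. So the map is bijective. Thus $H^{-l}(Q)[l]\to Q$ provides a section, and we dualize back. ∎

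## 3. Uniform semistable alterations

Let $B$ be an affine scheme with a smooth map $(s_1,\dots,s_r):B\to\mathbb A^r_{\mathbb Z}$. A **standard family** of relative dimension $n$ is a separated $B$-scheme $\mathcal Y$ of finite type, with finitely many effective Cartier divisors $\mathcal D_\lambda$, that is covered by charts. A **chart** is an affine open $\mathcal W$ with an étale $B$-morphism to
$$\operatorname{Spec}\ \mathcal O(B)[z_1,\dots,z_{n+r}]\Big/\Big(s_i-\prod_{j\in J_i}z_j:\ 1\le i\le r\Big),$$
where the sets $J_i$ are disjoint and nonempty. We require that each $z_j$ is a unit or an equation on $\mathcal W$ of some $\mathcal D_\lambda$, and that each $\mathcal D_\lambda$ meeting $\mathcal W$ has some $z_j$ as an equation.

We number the coordinates so that $n+i\in J_i$. The sheaf $\Omega^1$ of relative logarithmic differentials then has the basis $d\log z_1,\dots,d\log z_n$ on $\mathcal W$.

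A **standard $V$-scheme** is a pullback $Y=\mathcal Y\times_B\operatorname{Spec}V$ for which the images $a_i\in V$ of the $s_i$ are nonzero. Its *boundary* is the union of the special fibre and the preimages of the $\mathcal D_\lambda$.

Such a $Y$ is a flat local complete intersection over $V$, with smooth generic fibre and geometrically reduced special fibre. Hence it is normal. It is log smooth over $V$, hence log regular. So a regular function that is invertible off the boundary is Zariski locally a unit times a monomial in $\pi$ and the $z_j$ [Ka, 8.2 and 11.6]. These properties persist under extensions of DVRs and under Noetherian ind-étale base change.

**Proposition 3.1.** *For every $c$ there is $C_1$ with the following property. Let $p>C_1$, and let $\Lambda$ be a field of characteristic $p$ or a DVR of mixed characteristic $(0,p)$, with fraction field $K$. Let $X\subset\mathbb P^N_\Lambda$, with $N\le c$, be an integral closed subscheme such that $X_K$ is an irreducible component of the zero set of some forms of degree at most $c$. Let $F$ be a form of degree at most $c$ that does not vanish on $X_K$.*

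*Then there are an extension $K'/K$ of degree at most $C_1$, an integral scheme $Y$ that is projective and flat over the integral closure $\Lambda'$ of $\Lambda$ in $K'$, and a $\Lambda$-morphism $\varphi:Y\to X$, such that:*

* *(a) $Y_{K'}$ is geometrically integral and maps birationally onto a reduced irreducible component of $X_{K'}$. In particular, $\varphi$ is an alteration of degree at most $C_1$.*
* *(b) Every fibre of $\varphi$ has a closed point of degree at most $C_1$.*
* *(c) For every local ring $(R,\mathfrak m)$ of $X$, we have $H^i_{\mathfrak m}(Y_R,\mathcal O)=0$ for $i\ne\dim R$.*
* *(d) If $\Lambda$ is a DVR, then $Y$ is standard over the localization of $\Lambda'$ at each maximal ideal, and the zero set of $F$ on $Y$ lies in the boundary.*

*Proof.* By linear algebra, the number of forms may be bounded in terms of $c$. So the forms, together with $F$, define a $K$-point of a fixed finite disjoint union $H$ of products of projective spaces over $\mathbb Z$. Let $\mathcal X\to H$ be the universal zero set of the forms other than $F$.

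By Noetherian induction, it suffices to show that each integral closed $H_0\subset H$ has a dense open subset whose $K$-points admit a common bound. If $H_0$ has positive characteristic, we exclude it by enlarging $C_1$. So assume that $H_0$ dominates $\operatorname{Spec}\mathbb Z$.

Consider the components of the geometric generic fibre of $\mathcal X_{H_0}$ on which $F\ne0$. Each is defined over a projective alteration of a component of $H_0\otimes\overline{\mathbb Q}$. Apply (F4) to each, with $\mathcal Z=\{F=0\}$. We obtain finitely many semistable families $\mathcal Y_\nu\to B_\nu$, with maps $\psi_\nu:\mathcal Y_\nu\to\mathbb P^N_{B_\nu}$ that are birational onto their images. Grauert–Riemenschneider vanishing and the projection formula give
$$R^i\psi_{\nu*}\omega_{\mathcal Y_\nu/B_\nu}=0\qquad(i>0).\tag{1}$$

Zariski locally on $B_\nu$, these families have charts as above. Indeed, near a given point, take equations of the boundary components through it, and absorb a unit into one coordinate of each $J_i$. If $s_i$ is a unit at the point, use $s_i$ itself as the only coordinate in $J_i$. Complete the coordinate system with units.

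Descend these data to a number field and spread them out. For a suitable integer $M$, we may assume:

* $B_\nu\to H_0[1/M]$ is projective and surjective;
* $\mathcal Y_\nu\to B_\nu$ is projective and is locally on $B_\nu$ a standard family, with $\{F=0\}$ in its boundary;
* (1) still holds.

By constructibility, there is a dense open $H^\circ\subset H_0[1/M]$ with two further properties. First, over $H^\circ$ each $B_\nu$ is finite étale and has empty boundary. Second, for each geometric point $y$ of $H^\circ$, every component of $\mathcal X_y$ on which $F\neq0$ is the birational image of an integral fibre $\mathcal Y_{\nu,y'}$, for some $\nu$ and some $y'$ over $y$.

Suppose that our $K$-point lies in $H^\circ$. Choose a geometric component of $X_K$. It corresponds to a point of some $B_\nu$ over an extension $K'$ of bounded degree. If $p>M$, this point extends to $\operatorname{Spec}\Lambda'\to B_\nu$ by properness. Let $Y$ be the pullback of $\mathcal Y_\nu$. It is flat with integral generic fibre, so it is integral and maps to $X$. This gives (a) and (d).

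For a morphism of finite type between Noetherian schemes, Noetherian induction shows that the nonempty fibres have closed points of bounded degree. Apply this to $\psi_\nu$, and multiply the bound by $[K':K]$. This gives (b).

Since $\mathcal Y_\nu$ is flat over $B_\nu$, the derived direct image of $\omega_{Y/\Lambda'}$ on $\mathbb P^N_{\Lambda'}$ is the derived pullback of $R\psi_{\nu*}\omega_{\mathcal Y_\nu/B_\nu}$. By (1), it lies in degrees $\le0$. Thus $R^i\varphi_*\omega_{Y/\Lambda'}=0$ for $i>0$. As $Y$ is Gorenstein and $\varphi$ is generically finite, Grothendieck duality and local duality give (c). ∎

## 4. Proof of Theorem A(3) and A(4)

Let $\mathfrak q$ be a minimal prime of $R$. Then $R/\mathfrak q$ is a local ring of a scheme $X$ as in Proposition 3.1, with $\Lambda=V$ if $\pi\notin\mathfrak q$, and $\Lambda=k$ otherwise. Take $F=1$ and $p>C_1$, and put $\mathcal C=R\Gamma(Y_{R/\mathfrak q},\mathcal O)$. By Proposition 3.1(b) and Lemma 2.2, every homomorphism from $R/\mathfrak q$ to a pseudo-rational local ring factors through $\mathcal C$ in the derived category.

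**Proof of (3).** The ring $S$ is reduced and its principal ideals are integrally closed. By cyclic purity, the same holds for $R$, so $R$ is a normal domain. Hence $R\to S$ is pure [Ho]. Let $E$ be the injective hull of the residue field of $R$. Localizing $S$ at a prime where the socle of $E$ survives in $E\otimes_RS$ preserves purity. So we may assume that $S$ is local.

The maps $H^i_{\mathfrak m}(R)\to H^i_{\mathfrak m}(S)$ are injective and factor through $H^i_{\mathfrak m}(\mathcal C)$. By Proposition 3.1(c), $R$ is Cohen–Macaulay. If $W\to\operatorname{Spec}R$ is proper birational, then Lemma 2.2 applies to $W$ with $m=1$, because $R\to S$ is injective. So $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(W,\mathcal O)$ is injective, where $d=\dim R$. Since $R$ is excellent, it is pseudo-rational. ∎

**Proof of (4).** Choose $\mathfrak q$ inside the kernel of $R\to T$. By torsion-freeness, $\dim R/\mathfrak q=\dim A$. By Proposition 3.1(c) and local duality, $Q=R\operatorname{Hom}_A(\mathcal C,A)$ is a module in degree zero. Since $A$ is regular,
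$$M\otimes_A^L\mathcal C\cong R\operatorname{Hom}_A(Q,M),$$
and this has no cohomology in negative degrees. The map on $\operatorname{Tor}_i$ factors through $H^{-i}(M\otimes^L_A\mathcal C)=0$. ∎

## 5. The comparison on a standard model

In this section, $V$ is complete with algebraically closed residue field. Let $\overline V$ be its integral closure in $\overline K$, with maximal ideal $\overline{\mathfrak m}=\overline{\mathfrak m}^2$.

Let $(P,\mathfrak n)$ be the henselization of $V[x_1,\dots,x_n]$ at a prime containing $\pi$, and let $d=\dim P$. Fix a nonzero multiple $g\in P$ of $px_1\cdots x_n$. Field extensions are taken inside a fixed algebraic closure of $\operatorname{Frac}P$ containing $\overline K$.

Let $S$ be a Noetherian normal domain over $V$ with $p$ in its Jacobson radical, and let $0\neq a\in pS$. Write $S^{[a]}$ for the union of the finite normal extensions of $S$ that are étale over $S[1/a]$.

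The completion of $S^{[a]}$ is perfectoid. Indeed, $S^{[a]}$ contains $\overline V$. It also contains the roots of $y^{p^2}-py-b$ for each $b\in S^{[a]}$, because the derivative of this polynomial at a root is $p$ times a unit. So Frobenius $S^{[a]}/p^{1/p}\to S^{[a]}/p$ is surjective. It is injective by normality, and [BMS, Lemma 3.10] applies.

Put $\overline A=P^{[g]}$. The next lemma adapts an argument from [CLMST, §5].

**Lemma 5.1.** *For every rational $\varepsilon>0$ and every $i$, the element $g^\varepsilon$ kills the kernel of $H^i_{\mathfrak n}(\overline A)\to H^i_{\mathfrak n}(P^+)$. In particular, it kills $H^i_{\mathfrak n}(\overline A)$ for $i<d$.*

*Proof.* The ring
$$P_\infty=P\otimes_{V[x]}\overline V[x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}]\subset\overline A$$
has perfectoid completion. It is a filtered union of regular local rings finite over $P$. By (F1), $P^+/p^m$ is faithfully flat over $P_\infty/p^m$. Let $\mathfrak j$ be the kernel of $\widehat{P_\infty}\to(\widehat{P_\infty}/g)_{\rm perfd}$.

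A class $\eta$ in the kernel comes from $H^i_{\mathfrak n}(A')$ for some finite $P$-algebra $A'\subset\overline A$ that is étale over $P[1/g]$. Every $P$-embedding $\sigma:A'\to P^+$ extends to an automorphism of $P^+$. So $\sigma(\eta)=0$ for every $\sigma$.

Put $U=(A'\otimes_P\widehat{P_\infty})_{\rm perfd}$. The map $A'\otimes_P\widehat{P^+}\to\prod_\sigma\widehat{P^+}$ is an isomorphism after inverting $g$. By (F2) and flatness, the kernel of
$$H^i_{\mathfrak n}(U)\otimes_{P_\infty}P^+=H^i_{\mathfrak n}\big((A'\otimes_P\widehat{P^+})_{\rm perfd}\big)\longrightarrow\prod_\sigma H^i_{\mathfrak n}(P^+)$$
is killed by $\mathfrak j$. By faithful flatness, $\mathfrak j\eta=0$ in $H^i_{\mathfrak n}(U)$. As $U$ maps to the completion of $\overline A$, we get $\mathfrak j\eta=0$ in $H^i_{\mathfrak n}(\overline A)$.

Perfectoid rings are reduced, so $g^\varepsilon$ vanishes in $(\widehat{\overline A}/g)_{\rm perfd}$. By base change in (F2), $g^\varepsilon\in(\mathfrak j,p^m)\widehat{\overline A}$ for all $m$. Since $\eta$ is $p$-power torsion, $g^\varepsilon\eta=0$. Finally, $H^i_{\mathfrak n}(P^+)=0$ for $i<d$ by (F1). ∎

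**Theorem 5.2.** *Let $p>n$. Let $Y_0$ be an integral standard $V$-scheme with an alteration $Y_0\to\mathbb P^n_V$ over $V$. Let $Y$ be a connected component of $Y_0\times_{\mathbb P^n_V}\operatorname{Spec}P$, and put $A=H^0(Y,\mathcal O_Y)$. Suppose that $g$ is invertible off the boundary of $Y$ and that $A[1/g]$ is étale over $P[1/g]$.*

*Let $w\in P^+$ have a positive power that lies in $A$ and divides a power of $g$. If $\eta\in H^d_{\mathfrak n}(A)$ satisfies $w\eta=0$ in $H^d_{\mathfrak n}(P^+)$, then $\eta$ maps to zero in*
$$H^d_{\mathfrak n}\big(Y,\mathcal O_Y(\lfloor\operatorname{div}(wp^{\delta_n})\rfloor)\big).$$

*Proof.* Let $\mathcal Y\to B$ be the family defining $Y_0$. For each finite extension $V_1$ of $V$, the scheme $Y\otimes V_1$ is normal. It is also connected, since it is proper over the henselian ring $P$ and its closed fibre is homeomorphic to that of $Y$. Hence $L=K(Y)\otimes_K\overline K$ is a field.

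We have $A\subset\overline A$, and $w$ and all roots of $g$ lie in $\overline A$. Let $G=\operatorname{Gal}(\operatorname{Frac}\overline A/L)$. All Galois modules whose cohomology we take are discrete, and $C^\bullet$ denotes continuous cochains.

**Step 1. For every rational $\varepsilon>0$, the class $\eta$ vanishes in $H^d_{\mathfrak n}\big(C^\bullet(G,(wg^\varepsilon)^{-1}\overline A)\big)$.**

This group has a filtration whose graded pieces are subquotients of
$$H^a\big(G,H^{d-a}_{\mathfrak n}((wg^\varepsilon)^{-1}\overline A)\big),\qquad 0\le a\le d.$$
By Lemma 5.1, $g^\varepsilon w\eta=0$ in $H^d_{\mathfrak n}(\overline A)$. So $\eta$ vanishes in the piece with $a=0$. By the same lemma, increasing $\varepsilon$ induces the zero map on every piece with $a>0$. Hence $\eta$ vanishes when $\varepsilon$ is replaced by $(d+1)\varepsilon$. Since $\varepsilon$ is arbitrary, the claim follows.

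**Step 2. A covering of $Y$.**

Fix $\varepsilon$ and put $u=wg^\varepsilon$. Define a quasi-coherent sheaf $\mathcal F$ on $Y$ by
$$\mathcal F(W)=\{a\in L: au\text{ is integral over }\mathcal O(W)\}$$
for nonempty affine opens $W$. For a $p$-torsion-free module $M$, write $M^\dagger=M[1/p]/M$. Then $R\Gamma_{\mathfrak n}(M^\dagger)=R\Gamma_{\mathfrak n}(M)[1]$.

Cover $Y$ by finitely many affine opens $W_\alpha$, each mapping into a chart $\mathcal W_\alpha$ of $\mathcal Y$. Choose them so that on each $W_\alpha$ a power of $u$ is a unit times a monomial in $\pi$ and the $z_j$. For a nonempty set $I$ of indices, let $W_I$ and $\mathcal W_I$ be the corresponding intersections. Let $S_I$ be the localization of $\mathcal O(W_I)$ at $1+p\mathcal O(W_I)$.

If $S_I=0$, all complexes indexed by $I$ below are taken to be zero. Otherwise, choose $\alpha\in I$, use its coordinates $z_j$, and put
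$$\overline S_I=S_I^{[pz_1\cdots z_{n+r}]},\qquad G_I=\operatorname{Gal}(\operatorname{Frac}\overline S_I/L),\qquad M_I=(u^{-1}\overline S_I)^\dagger.$$
These depend only on the boundary, not on $\alpha$, and they are functorial in $I$. Since $g$ is invertible off the boundary, $\overline A\subset\overline S_I$. Put
$$\mathcal F_I=(u^{-1}\overline S_I)^{G_I}=\mathcal F(W_I)\otimes S_I,$$
so that $\mathcal F_I^\dagger=\mathcal F(W_I)^\dagger$.

Let $O_I$ be the completion of $\overline S_I$. It is perfectoid and $p$-torsion-free. Each $z_j$ is a nonzerodivisor in $O_I$. Indeed, if $j\in J_i$, then $z_j$ divides $a_i$. For the other $j$, the locus $p=z_j=0$ has codimension at least two, so $z_j$ is a nonzerodivisor modulo $p^m$ in every finite normal extension of $S_I$.

**Step 3. The torsor of logarithmic lifts.**

Fix a compatible system $\zeta^\flat=(1,\zeta_p,\zeta_{p^2},\dots)$ of primitive roots of unity, and put
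$$\rho=\zeta_p-1,\qquad \xi=\frac{[\zeta^\flat]-1}{[\zeta^\flat]^{1/p}-1}.$$
The ring $\mathbb A_I=A_{\rm inf}(O_I)/\xi^2$ is a square-zero extension of $O_I$ by the free module $\xi O_I$ [BMS, §3]. The group $G_I$ acts on it and fixes $\xi$. In $\mathbb A_I$ we have
$$[\zeta^\flat]^\gamma=1+\gamma\rho\xi\qquad(\gamma\in\mathbb Z_p).\tag{2}$$

Fix compatible roots of all orders of each $a_i$ in $\overline V$. Since $B$ is smooth over $\mathbb A^r_{\mathbb Z}$, the map $\mathcal O(B)\to V$ lifts to a map
$$\beta:\mathcal O(B)\to A_{\rm inf}(\widehat{\overline V})/\xi^2,\qquad \beta(s_i)=[a_i^\flat].$$
We fix one such $\beta$ and use it for all $I$.

Let $\mathcal L_I$ be the set of ring maps $\phi:\mathcal O(\mathcal W_I)\to\mathbb A_I$ that extend $\beta$, lift the natural map to $O_I$, and satisfy
$$\phi(z_j)\in[z_j^\flat]\,\mathbb A_I^\times\quad\text{for all }j.$$
Here $z_j^\flat$ is a compatible system of $p$-power roots in $\overline S_I$. The last condition is automatic for units. It is unchanged if $z_j$ is multiplied by a unit or if the roots are changed. So $\mathcal L_I$ does not depend on the choice of $\alpha\in I$, and it is stable under $G_I$.

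Choose compatible roots of all orders of the $z_j$ such that $\prod_{j\in J_i}z_j^{1/m}=a_i^{1/m}$. By étaleness of the chart, there is a unique $\phi_0\in\mathcal L_I$ with $\phi_0(z_j)=[z_j^\flat]$.

Since the $z_j$ are nonzerodivisors, every $\phi\in\mathcal L_I$ has the form
$$\phi(z_j)=[z_j^\flat](1+\xi y_j)$$
for unique $y_j\in O_I$, and these satisfy $\sum_{j\in J_i}y_j=0$. Conversely, by étaleness, every such tuple $(y_j)$ defines a unique $\phi$. Thus $\mathcal L_I$ is a $G_I$-equivariant torsor under $\operatorname{Hom}(\Omega^1(\mathcal W_I),O_I)$, where $\partial$ acts by $\phi\mapsto\phi+\xi\,\partial\circ d$. The functions $y_1,\dots,y_n$ are affine coordinates on it.

Define homomorphisms $\gamma_j:G_I\to\mathbb Z_p$ by $\sigma z_j^\flat=(\zeta^\flat)^{\gamma_j(\sigma)}z_j^\flat$. By (2), the action on the coordinate functions is
$$\sigma(y_j)=y_j-\rho\gamma_j(\sigma).\tag{3}$$

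Let $E_I^m$ be the $m$-th symmetric power of the $O_I$-module of affine functions on $\mathcal L_I$. In coordinates, $E_I^m=O_I[y_1,\dots,y_n]_{\le m}$. Taking the linear part of an affine function gives a canonical differential, with $y_j\mapsto d\log z_j$. We obtain an equivariant $O_I$-linear complex
$$\mathrm{DR}_I=\big[E_I^n\to E_I^{n-1}\otimes\Omega^1\to\dots\to E^0_I\otimes\Omega^n\big].$$
In coordinates, it is the sum of the parts of weights $0,\dots,n$ of the polynomial de Rham complex. Since $n<p$, the Euler homotopy contracts the parts of positive weight. So $M_I\to M_I\otimes_{O_I}\mathrm{DR}_I$ is a quasi-isomorphism of complexes of discrete $G_I$-modules.

These constructions are functorial for $I\subset I'$. Indeed, a lift $\mathcal O(\mathcal W_I)\to\mathbb A_I\to\mathbb A_{I'}$ extends uniquely to $\mathcal O(\mathcal W_{I'})$, because $\operatorname{Spec}O_{I'}$ maps into that open subset.

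Forms that are constant in $y$ and have coefficients in $\mathcal F_I^\dagger$ are closed and invariant. They give a map of complexes, functorial in $I$,
$$\Psi_I:\ \bigoplus_{i=0}^n\mathcal F_I^\dagger\otimes\Omega^i[-i]\longrightarrow C^\bullet(G_I,M_I\otimes\mathrm{DR}_I).$$

**Step 4. For $0\le i\le n$, the kernel of $H^i(\Psi_I)$ is killed by $\rho^i\overline{\mathfrak m}$ and its cokernel is killed by $\rho\overline{\mathfrak m}$. For $i>n$, its target is killed by $\overline{\mathfrak m}$.**

The ring $S_I$ is ind-étale over $Q=V[z]/(\prod_{j\in J_i}z_j-a_i)_i$. Put
$$Q_\infty=\varinjlim_m\overline V[z^{1/m}]\Big/\Big(\prod_{j\in J_i}z_j^{1/m}-a_i^{1/m}\Big)_i,\qquad S_\infty=S_I\otimes_QQ_\infty.$$
The ring $Q_\infty$ is a union of normal rings of the same shape as $Q$. It has a $\overline V$-basis consisting of the monomials $z^q$ with $q\in\mathbb Q_{\ge0}^{n+r}$ and $\min_{j\in J_i}q_j=0$ for all $i$. This basis shows that Frobenius $Q_\infty/p^{1/p}\to Q_\infty/p$ is bijective. So $S_\infty$ is normal and Frobenius is surjective on $S_\infty/p$.

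The Kummer group $\Gamma=\widehat{\mathbb Z}(1)^n$ of $z_1,\dots,z_n$ acts on $S_\infty$. The image $S'_\infty$ of $S_\infty$ in $\overline S_I$ is the integral closure of $S_I$ in the extension of $L$ generated by all the roots of the $z_j$. Its completion is perfectoid. Its Galois group is a closed subgroup $\Gamma'\subset\Gamma$. At each finite level the Kummer group permutes the connected components transitively, so $S_\infty$ is coinduced from the $\Gamma'$-module $S'_\infty$.

Write $u\overline S_I=u_0\overline S_I$, where $u_0$ is a monomial in $\pi$ and the $z_j$ with rational exponents. By Abhyankar's lemma, $\overline S_I[1/p]$ is a union of finite étale extensions of $S'_\infty[1/p]$. By (F3), the Hochschild–Serre spectral sequence and Shapiro's lemma, the maps
$$H^i\big(\Gamma,(u_0^{-1}S_\infty)^\dagger\big)\to H^i(G_I,M_I)$$
have kernel and cokernel killed by $\overline{\mathfrak m}$. The source vanishes for $i>n$.

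The monomial basis decomposes $u_0^{-1}S_\infty$ into eigenspaces for the finite order characters $\chi$ of $\Gamma$. The cohomology of the $\chi$-part is killed by every $\chi(\sigma)-1$. If $\chi\ne1$, some $\chi(\sigma)$ has prime order, and then $\chi(\sigma)-1$ divides $\rho$. The eigenspace for $\chi=1$ is $\mathcal F_I$, and
$$H^i(\Gamma,\mathcal F_I^\dagger)=\bigoplus_{j_1<\dots<j_i\le n}\mathcal F_I^\dagger\cdot\gamma_{j_1}\cup\dots\cup\gamma_{j_i}.$$
So the natural map $\Theta^i:H^i(\Gamma,\mathcal F_I^\dagger)\to H^i(G_I,M_I)$ has kernel killed by $\overline{\mathfrak m}$ and cokernel killed by $\rho\overline{\mathfrak m}$.

To compare $\Psi_I$ with $\Theta^i$, put $\mathfrak o=\mathbb Z_p[\zeta_p]$, and consider the resolutions
$$[\mathfrak o\oplus\mathfrak o y_j\to\mathfrak o\,d\log z_j]$$
of the trivial module $\mathfrak o$. By (3), the class of $d\log z_j$ in this resolution is $\pm\rho\gamma_j$. The tensor product of these $n$ resolutions maps equivariantly to $\mathrm{DR}_I$. Hence, for $a\in\mathcal F_I^\dagger$,
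$$H^i(\Psi_I)(a\,d\log z_{j_1}\wedge\dots\wedge d\log z_{j_i})=\pm\Theta^i(\rho^ia\,\gamma_{j_1}\cup\dots\cup\gamma_{j_i}).$$
Multiplication by $\rho$ is surjective on $\mathcal F_I^\dagger$, so the claim follows.

**Step 5. Conclusion.**

Let $\Psi$ be the map of total Čech complexes induced by the $\Psi_I$. Filter its cone by the canonical truncations of the cones of the $\Psi_I$. This filtration is finite in each cohomological degree. The exponents of $\rho$ in Step 4 add up to
$$\sum_{i=0}^n(i+1)=\frac{(n+1)(n+2)}2,$$
and $\rho^{p-1}$ is a unit times $p$. Hence $p^{\delta_n}\overline{\mathfrak m}$ kills every local cohomology module of the cone of $\Psi$. It therefore kills the kernel of $H^{d-1}_{\mathfrak n}(\Psi)$.

The source of $H^{d-1}_{\mathfrak n}(\Psi)$ has
$$H^{d-1}_{\mathfrak n}(Y,\mathcal F^\dagger)=H^d_{\mathfrak n}(Y,\mathcal F)$$
as a direct summand, namely the part with $i=0$. The resulting map from $A^\dagger$ to the target of $\Psi$ factors through $C^\bullet(G,(u^{-1}\overline A)^\dagger)$. By Step 1, the image of $\eta$ in $H^d_{\mathfrak n}(Y,\mathcal F)$ lies in the kernel of $H^{d-1}_{\mathfrak n}(\Psi)$. So it is killed by $p^{\delta_n+\varepsilon}$.

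Equivalently, $\eta$ vanishes in $H^d_{\mathfrak n}(Y,p^{-\delta_n-\varepsilon}\mathcal F)$. Put $u'=up^{\delta_n+\varepsilon}$. Cohomology commutes with filtered colimits, so $\eta$ vanishes in
$$H^d_{\mathfrak n}\big(Y\otimes V_1,\mathcal O(\lfloor\operatorname{div}u'\rfloor)\big)$$
for some finite extension $V_1/V$.

This extension is totally ramified, with basis $1,\varpi,\dots,\varpi^{m-1}$ for a uniformizer $\varpi$. We claim that $\sum b_l\varpi^l\mapsto b_0$, where $b_l\in K(Y)$, retracts the last sheaf onto $\mathcal O_Y(\lfloor\operatorname{div}u'\rfloor)$. Along horizontal prime divisors this holds because the base change is étale. Along a vertical prime divisor of $Y$, its valuation $v$ has $v(\pi)=1$, because the special fibre is reduced. Therefore
$$v\Big(\sum b_l\varpi^l\Big)=\min_l\big(v(b_l)+l/m\big)\le v(b_0),$$
which proves the claim.

So $\eta$ vanishes in $H^d_{\mathfrak n}(Y,\mathcal O_Y(\lfloor\operatorname{div}u'\rfloor))$. Finally, $u'=wp^{\delta_n}(pg)^\varepsilon$, so $\lfloor\operatorname{div}u'\rfloor=\lfloor\operatorname{div}(wp^{\delta_n})\rfloor$ on $Y$ when $\varepsilon$ is small. ∎

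## 6. Proofs of the remaining statements

Now $V$ is again arbitrary.

### Proof of Theorem B

**A bounded projection.** Write $R=\mathcal O_{X,x}$, with $X\subset\mathbb P^N_V$ as in Proposition 3.1. Both fibres of $X$ have dimension $n$ and degree $\nu\le c^c$. Assume $p>\nu$. Then a vector space over $k$ is not a union of $\nu$ proper subspaces. So we can successively choose linear forms $\ell_0,\dots,\ell_n$ over $V$ with no common zero on $X$. They define a finite map $X\to\mathbb P^n_V$.

We may assume $\ell_0(x)\ne0$. Put $x_i=\ell_i/\ell_0$, and let $A_0$ be the coordinate ring of $\{\ell_0\neq0\}\subset X$. It is finite over $V[x_1,\dots,x_n]$.

Up to a unit of $R$, the element $f$ is a form of degree $c$ divided by $\ell_0^c$. The norm $g_1$ of this quotient is a polynomial in the $x_i$ of degree at most $c\nu$. Choose a linear form $\ell$ over $V$ such that $\ell/\ell_0$ generates the function field extension. Its discriminant $g_2$ is a polynomial of degree at most $\nu(\nu-1)$. Put
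$$g=px_1\cdots x_ng_1g_2.$$
Then $g$ has bounded degree, $A_0[1/g]$ is étale over $V[x_1,\dots,x_n][1/g]$, and $\pi f$ divides $g$ in $R$.

Apply Proposition 3.1 to $X$ and the form $\ell_0^{\deg g}g$. This gives $K'$, $V'$ and $Y$, with a constant $C_1$ depending only on $c$. Assume $p>\max(C_1,n)$, and put $w=h^t$. We claim that
$$N_+(w)\subset N_{Y_R}(wp^{\delta_n}).\tag{4}$$

**Reduction to Theorem 5.2.** Choose an extension $V\subset\widetilde V$ of DVRs with the same uniformizer, where $\widetilde V$ is complete with algebraically closed residue field. Since $[K':K]<p$, the residue extensions of $V'/V$ are separable. So $V'\otimes_V\widetilde V$ is a finite product of complete DVRs $V_a$, each of ramification index one over a localization of $V'$. Each $Y_a=Y\otimes_{V'}V_a$ is integral and standard.

Let $\mathfrak p\subset V[x_1,\dots,x_n]$ be the prime under $x$. Let $\widetilde P$ be the henselization of $\widetilde V[x_1,\dots,x_n]$ at a minimal prime of the extension of $\mathfrak p$. It has dimension $d$, and each $P_a=\widetilde P\otimes_{\widetilde V}V_a$ is a ring of the kind considered in §5.

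The finite $\widetilde P$-algebra $A_0\otimes\widetilde P$ has a local factor $\widetilde R$ whose closed point lies over $x$. The map $R\to\widetilde R$ is faithfully flat, and $\mathfrak m\widetilde R$ is primary to the maximal ideal.

The scheme $\widetilde Y=Y_R\otimes_R\widetilde R$ is a disjoint union of connected components of the schemes $Y_a\times_{\mathbb P^n}\operatorname{Spec}P_a$. Each such component satisfies the hypotheses of Theorem 5.2. The boundary condition is Proposition 3.1(d). For the étaleness condition, note that $A_0[1/g]\otimes_KK'$ is normal. By Proposition 3.1(a), the ring of functions on the part of $Y$ over $\operatorname{Spec}A_0[1/g]$ is a direct factor of it. Étaleness then follows by flat base change.

Let $\eta\in N_+(w)$. The map from $R$ to the ring of functions on a component of $\widetilde Y$ extends to absolute integral closures. So Theorem 5.2 shows that $\eta$ vanishes in
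$$H^d_{\mathfrak m}\big(\widetilde Y,\mathcal O(\lfloor\operatorname{div}(wp^{\delta_n})\rfloor)\big).$$
The map $\widetilde Y\to Y_R$ is flat, and each boundary component pulls back to a reduced divisor. Hence rounding down commutes with this pullback. Faithfully flat base change now gives (4).

**Conclusion.** By (F1), (4) and Lemma 2.1,
$$N_{\rm bir}(w)\subset N_+(w)\subset N_{Y_R}(wp^{\delta_n})\subset N_{\rm bir}(wp^{\delta_n}).$$
Taking annihilators gives the two inclusions.

Suppose that $bt\in\mathbb Z$. On $Y_R$, the coefficients of $\operatorname{div}w$ lie in $\frac1b\mathbb Z$, and those of $\operatorname{div}p$ are at most $eC_1$. For a suitable $C$, the inequality $p>Cbe$ implies $\delta_neC_1<1/b$. Then $\lfloor\operatorname{div}(wp^{\delta_n})\rfloor=\lfloor\operatorname{div}w\rfloor$ on $Y_R$. So (4) and Lemma 2.1 give $N_+(w)=N_{\rm bir}(w)$. ∎

### Proof of Theorem A(1)

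It suffices to treat pairs. Use the projection and the element $g$ constructed above. The trace is a section of $\omega_R$ that generates it where $g\neq0$. So we may choose $K_R$ effective and supported on $\{g=0\}$.

Write $b(K_R+\Delta)=\operatorname{div}h$, and put $w=h^{1/b}$. Then $h\in R$ divides a power of $g$. Up to a unit of $R$, the element $g$ is a polynomial of bounded degree in the $T_i$. So Theorem B, applied with a larger $c$, gives $N_+(w)=N_{\rm bir}(w)$.

The module $E=H^d_{\mathfrak m}(R(K_R))$ is the injective hull of the residue field. The map $H^d_{\mathfrak m}(R)\to E$ is surjective, since $R(K_R)/R$ is torsion. For a normal proper birational $\mu:Z\to\operatorname{Spec}R$, the map
$$E\to H^d_{\mathfrak m}(Z,\mathcal O_Z(\lfloor\operatorname{div}w\rfloor))$$
is Matlis dual to the inclusion
$$H^0\big(Z,\mathcal O_Z(\lceil K_Z-\mu^*(K_R+\Delta)\rceil)\big)\subset R.$$
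This inclusion is an equality because $(R,\Delta)$ is klt. Thus $N_{\rm bir}(w)$, and hence $N_+(w)$, is the kernel of $H^d_{\mathfrak m}(R)\to E$.

It follows that the map $E\to H^d_{\mathfrak m}(R^+)$ induced by $w:R(K_R)\to R^+$ is injective. It factors through $E\to E\otimes_RR^+$, so $R\to R^+$ is pure. Every module-finite extension $S$ of $R$ admits an $R$-algebra map to $R^+$. Hence $R\to S$ is pure, and therefore splits. ∎

### Proof of Theorem A(2)

Pseudo-rationality gives $N_{\rm bir}(1)=0$. By Theorem B, $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(R^+)$ is injective. For a system of parameters $\mathbf y$, the module $R/(\mathbf y)$ embeds in $H^d_{\mathfrak m}(R)$, because $R$ is Cohen–Macaulay. Hence $(\mathbf y)R^+\cap R=(\mathbf y)$. If $R$ is Gorenstein, then $H^d_{\mathfrak m}(R)=E$, so $R\to R^+$ is pure. ∎

### Proof of Corollary C

(1) The log discrepancy of a divisorial valuation $v$ over $R$ is positive. It is at least $\operatorname{lct}(f)v(f)$, and it is at least $v(\pi)$. So $(R,f^t\pi^{e\delta_n})$ is klt whenever $t/\operatorname{lct}(f)+e\delta_n<1$. For these $t$, Theorem B gives $N_+(f^t)=0$. The upper bound follows from (F1).

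(2) Spread out a log resolution of $f$ over $\mathbb Q$. For large $p$, this gives a log resolution of $pf$ that is smooth over $\mathbb Z_p$. On it, $\operatorname{div}p$ is reduced and has no component in common with $\operatorname{div}f$. Once $\delta_n<1$, we have
$$\lfloor t\operatorname{div}f+\delta_n\operatorname{div}p\rfloor=\lfloor t\operatorname{div}f\rfloor\quad\text{for all }t.$$
Multiplier ideals are computed on any log resolution, so the two outer terms in Theorem B coincide. For large $p$, the components of $\operatorname{div}f$ whose images contain $(p,T)$ are exactly those whose images contain the origin over $\mathbb Q$. Hence the log canonical thresholds at these two points agree. ∎

## 7. The ramification bound is necessary

Let $p\ge5$ with $p\equiv2\pmod3$, and suppose $e\ge p$. Put
$$R=\big(V[x,y,z]/(x^3+y^3+z^3+\pi^{3p})\big)_{(\pi,x,y,z)}.$$
This ring has complexity at most $3$. It is a three-dimensional hypersurface with an isolated singularity, so it is normal and Gorenstein.

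**The ring $R$ is klt and pseudo-rational.** Blow up the regular sequence $(x,y,z,\pi^p)$ in $\mathbb A^3_V$. The relative canonical divisor is three times the exceptional Cartier divisor, and the equation vanishes to order three along that divisor. So the strict transform is crepant over $R$.

One chart of the strict transform is smooth over $V$. The other three have the form
$$1+y_1^3+z_1^3+s^3=0,\qquad xs=\pi^p.$$
Such a chart is smooth over $V$ where $s\neq0$. Along $s=0$, it is smooth over $V[x,s]/(xs-\pi^p)$, a Du Val singularity of type $A_{p-1}$. So $R$ is canonical, hence klt. Being Gorenstein, it is also pseudo-rational by local duality.

**The ring $R$ is not a splinter.** Put $m=(2p-1)/3$. Every monomial of $(y^3+z^3)^m$ has degree $2p-1$, so it is divisible by $y^p$ or by $z^p$. Hence
$$x^{2p}=x(x^3)^m=r_1y^p+r_2z^p+r_3\pi^p$$
for some $r_i\in R$. Since $\pi^p$ divides $p$, we get
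$$\big(x^2-r_1^{1/p}y-r_2^{1/p}z\big)^p\in\pi^pR^+.$$
By normality of $R^+$, it follows that $x^2\in(y,z,\pi)R^+$. But $x^2\ne0$ in $R/(y,z,\pi)=k[x]/(x^3)$. So this parameter ideal is not contracted from some finite extension.

Taking $e=p$ shows that the bound $Ce$ in Theorem A(1), with $b=1$, and in Theorem A(2) cannot be replaced by any function that is $o(e)$. The same computation works over $k[[t]]$ with $\pi=t$.

## References

* [AGT] A. Abbes, M. Gros, T. Tsuji, *The p-adic Simpson correspondence*, Ann. of Math. Studies 193 (2016).
* [AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).
* [ALT] K. Adiprasito, G. Liu, M. Temkin, *Semistable reduction in characteristic 0*, arXiv:1810.03131.
* [An1] Y. André, *La conjecture du facteur direct*, Publ. Math. IHÉS 127 (2018).
* [An2] Y. André, *Weak functoriality of Cohen–Macaulay algebras*, J. Amer. Math. Soc. 33 (2020).
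* [Bh1] B. Bhatt, *On the direct summand conjecture and its derived variant*, Invent. Math. 212 (2018).
* [Bh2] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.
* [B+1] B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).
* [B+2] B. Bhatt et al., *Test ideals in mixed characteristic: a unified theory up to perturbation*, arXiv:2401.00615.
* [BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral p-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).
* [BS] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022).
* [Bo] J.-F. Boutot, *Singularités rationnelles et quotients par les groupes réductifs*, Invent. Math. 88 (1987).
* [CLMST] H. Cai, S. Lee, L. Ma, K. Schwede, K. Tucker, *Perfectoid signature, perfectoid Hilbert–Kunz multiplicity, and an application to local fundamental groups*, arXiv:2209.04046.
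* [CPQST] H. Cai, S. Pande, E. Quinlan-Gallego, K. Schwede, K. Tucker, *Plus-pure thresholds of some cusp-like singularities in mixed characteristic*, arXiv:2501.07528.
* [DK] C. Davis, K. Kedlaya, *On the Witt vector Frobenius*, Proc. Amer. Math. Soc. 142 (2014).
* [DI] P. Deligne, L. Illusie, *Relèvements modulo p² et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
* [De] J. Denef, *Geometric proofs of theorems of Ax–Kochen and Eršov*, Amer. J. Math. 138 (2016).
* [Fa] G. Faltings, *Almost étale extensions*, Astérisque 279 (2002).
* [HM] R. Heitmann, L. Ma, *Big Cohen–Macaulay algebras and the vanishing conjecture for maps of Tor in mixed characteristic*, Algebra Number Theory 12 (2018).
* [Ho] M. Hochster, *Cyclic purity versus purity in excellent Noetherian rings*, Trans. Amer. Math. Soc. 231 (1977).
* [Ka] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).
* [Ko] S. Kovács, *A characterization of rational singularities*, Duke Math. J. 102 (2000).
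* [LT] J. Lipman, B. Teissier, *Pseudo-rational local rings and a theorem of Briançon–Skoda about integral closures of ideals*, Michigan Math. J. 28 (1981).
* [Ly] S. Lyu, *On some properties of birational derived splinters*, arXiv:2210.03193.
* [Ma] L. Ma, *The vanishing conjecture for maps of Tor and derived splinters*, J. Eur. Math. Soc. 20 (2018).
* [MS] L. Ma, K. Schwede, *Singularities in mixed characteristic via perfectoid big Cohen–Macaulay algebras*, Duke Math. J. 170 (2021).
* [MSTWW] L. Ma, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *An analog of adjoint ideals and PLT singularities in mixed characteristic*, arXiv:1910.14665.
* [Sch] H. Schoutens, *Mixed characteristic homological theorems in low degrees*, C. R. Math. Acad. Sci. Paris 336 (2003).
* [Ya] T. Yamaguchi, *BCM-regularity of diagonal hypersurfaces and plus-pure thresholds in mixed characteristic*, arXiv:2605.22419.
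* [Yo] S. Yoshikawa, *Perfectoid splitting and global +-regularity for smooth hypersurfaces*, arXiv:2604.27270.
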